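# A triangulated category without good octahedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beilinson, Bernstein and Deligne proposed strengthening the octahedral axiom by requiring both Mayer–Vietoris triangles of an octahedron to be distinguished. We show that this does not follow from Verdier's axioms. The counterexample exists over every field. It is a new triangulation of the bounded derived category of an explicit finite-dimensional algebra. It admits no higher triangulation and no filtered enhancement. It has a bounded t-structure with no realization functor, and a bounded weight structure with no strong weight complex functor. The last fact disproves a conjecture of Bondarko.

## 1. The problem and the result

Let $X\xrightarrow{f}Y\xrightarrow{g}Z$ be morphisms in a triangulated category, and put $h=gf$. An *octahedron* on $(f,g)$ consists of four distinguished triangles

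$$X\xrightarrow{f}Y\xrightarrow{f'}U\xrightarrow{f''}\Sigma X,\qquad Y\xrightarrow{g}Z\xrightarrow{g'}W\xrightarrow{g''}\Sigma Y,$$
$$X\xrightarrow{h}Z\xrightarrow{h'}V\xrightarrow{h''}\Sigma X,\qquad U\xrightarrow{j}V\xrightarrow{j'}W\xrightarrow{j''}\Sigma U$$

such that

$$jf'=h'g,\quad h''j=f'',\quad j'h'=g',\quad g''j'=\Sigma f\circ h'',\quad j''=\Sigma f'\circ g''.\tag{1}$$

It is *good* if the following two triangles are also distinguished:

$$Y\xrightarrow{\binom{f'}{g}}U\oplus Z\xrightarrow{(-j,\;h')}V\xrightarrow{\Sigma f\circ h''}\Sigma Y,\tag{MV1}$$
$$V\xrightarrow{\binom{h''}{j'}}\Sigma X\oplus W\xrightarrow{(\Sigma f,\;-g'')}\Sigma Y\xrightarrow{\Sigma(h'g)}\Sigma V.\tag{MV2}$$

**Problem.** Does every composable pair in every triangulated category have a good octahedron?

The problem goes back to [BBD, Remarque 1.1.13]. May calls categories with this property *strong* [May, Def. 3.8]. Canonaco and Ornaghi record the problem as open in [CO, Rem. 2.1].

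### Previous results

- Either one of the two triangles can always be made distinguished (Neeman [N1, Thm. 1.8], [N2, Prop. 1.4.6]). Both can be in the usual examples [BBD] and in Heller triangulated categories (Künzer [Kü, §3.4]).
- Triangulated categories without enhancements were constructed by Muro–Schwede–Strickland [MSS] and Rizzardo–Van den Bergh [RV]. A further example is due to Díaz Cabrera–Muro [DM1] and He–Le [HL].
- Chen, Ivanov, Liu, Lu, Sosnilo and Zhang proved that (TR4) is independent of (TR1)–(TR3) [CIL]. Díaz Cabrera and Muro gave a cohomological criterion for (TR4) [DM2].
- Filtered enhancements exist for base categories of stable derivators (Modoi [Mo]), and they yield realization functors [Be].
- Bondarko conjectured that every weight structure has a strong weight complex functor [Bo, Conj. 3.3.3]. This is known in the presence of suitable enhancements [Bo, Sch, So].

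To my knowledge, no triangulated category was known to fail the property in the Problem.

### New results

**Theorem A.** Let $k$ be any field. There is a $k$-algebra $\Lambda$ of dimension $65$ and finite global dimension, and a class of triangles in $D^b(\operatorname{mod}\Lambda)$, with the following properties.

1. With the usual shift, this class satisfies (TR1)–(TR4). Call the resulting triangulated category $\mathcal T^\sharp$.
2. Some composable pair in $\mathcal T^\sharp$ has no good octahedron.

**Corollary B.**

1. The triangulation of $\mathcal T^\sharp$ does not extend to a triangulation of order $3$ in the sense of Maltsiniotis and Balmer [Ba, §5]. It does not come from a Heller triangulation.
2. There is no filtered triangulated category over $\mathcal T^\sharp$ in the sense of Beilinson.
3. $\mathcal T^\sharp$ has a tilting object with endomorphism algebra $\Lambda$, but it is not triangle equivalent to the usual $D^b(\operatorname{mod}\Lambda)$.
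4. $\mathcal T^\sharp$ has a bounded t-structure with no realization functor.
5. $\mathcal T^\sharp$ has a bounded weight structure with no strong weight complex functor. Thus [Bo, Conj. 3.3.3] is false.

### Method

Klapproth, Msapato and Shah [KMS, §4.2], following Balmer–Schlichting [BS], lift an idempotent to a whole distinguished sequence by applying a polynomial to an arbitrary lift. They then define new distinguished sequences from the resulting summands. We use a similar, classical lifting of idempotents in finite-dimensional algebras to split exact sequences into small pieces (Lemma 3.2), and we rescale each piece separately.

The derived category of type $A_3$ has six basic triangles, namely those of one good octahedron. We construct rescalings that change them by amounts $x_1,\dots,x_6$, subject only to $\sum x_i=0$. Each small piece involves at most four of the six amounts. So amounts with nonzero sum can be prescribed without violating Verdier's axioms, whereas a good octahedron involves all six at once.

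The general idea of perturbing a triangulation through the stable category of coherent functors is due to Heller [He], and is also used in [CIL]. Property (M2) below is related to the criteria for (TR4) in [CIL, DM2]. We verify the axioms directly.

## 2. A criterion for goodness

Exact functors preserve good octahedra.

**Lemma 2.1.** An octahedron with $\operatorname{Hom}(\Sigma X,V)=0=\operatorname{Hom}(\Sigma X,W)$ is good.

*Proof.* By [N1, Thm. 1.8], every commutative square between the first maps of two distinguished triangles extends to a morphism of triangles whose mapping cone is distinguished. Apply this to $(1_X,g)\colon f\to h$ and $(f,1_Z)\colon h\to g$. The hypotheses force the third components to be $j$ and $j'$. After the contractible summands given by $1_X$ and $1_Z$ are split off, the mapping cones become (MV1) and a rotation of (MV2). ∎

**Example 2.2.** Every composable pair in a homotopy category $K^b(\mathcal B)$ has a good octahedron. Indeed, let $\mathcal F$ be the free additive category on $\bullet\to\bullet\to\bullet$. Lemma 2.1 applies to the generating pair in $K^b(\mathcal F)$. Any two composable chain maps are the image of this pair under an exact functor $K^b(\mathcal F)\to K^b(\mathcal B)$, given by totalization.

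## 3. Six types

Let $A$ be the path algebra of type $A_3$ whose indecomposable projective right modules are related by inclusions
$$u\xrightarrow{a}y\xleftarrow{b}v .$$
An $A$-module $L$ is a diagram $L(u)\leftarrow L(y)\to L(v)$, where $L(P)=\operatorname{Hom}(P,L)$.

Put $\mathcal D=K^b(\operatorname{proj}A)\simeq D^b(\operatorname{mod}A)$. Let $z$ be the cone of $b$, that is, the $A$-module $y/v$. Define $w$ by the triangle
$$w\to u\oplus v\xrightarrow{(a,-b)}y\to\Sigma w.\tag{2}$$

Let $\mathcal A$ be the category of finitely presented contravariant functors on $\mathcal D$. It is a Hom-finite Frobenius abelian category. The Yoneda embedding identifies $\mathcal D$ with its projective-injective objects, and distinguished triangles give long exact sequences in $\mathcal A$ [N2, Ch. 5].

**Images, kernels and subobjects are formed in $\mathcal A$.** An inclusion of $A$-modules is usually not a monomorphism in $\mathcal A$.

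Write $\varphi\equiv\psi$ if $\varphi-\psi$ factors through a projective, and write $\underline{\mathcal A}$ for the stable category. We use two standard facts.

- **(F1)** Let $m\colon M\hookrightarrow P$ and $e\colon Q\twoheadrightarrow M'$, with $P,Q$ projective. A map $\varphi\colon M\to M'$ satisfies $\varphi\equiv0$ if and only if $\varphi=e\sigma m$ for some $\sigma\colon P\to Q$.
- **(F2)** In a morphism between short exact sequences with projective middle terms, the left component is $\equiv0$ if and only if the right component is.

Put $I=\operatorname{Im}a$ and $J=\operatorname{Im}b$. These are subobjects of $y$. Define
$$M_1=I\cap J,\quad M_2=I,\quad M_3=I/M_1,\quad M_4=J,\quad M_5=J/M_1,\quad M_6=I+J.$$

The indecomposables of $\mathcal D$ form the mesh category of $\mathbb ZA_3$ [Ha, I.5]. It has arrows $w_n\to u_n\to w_{n+1}$ and $w_n\to v_n\to w_{n+1}$. These squares commute, and the paths $u_n\to v_{n+1}$ and $v_n\to u_{n+1}$ vanish. Here $(w_0,u_0,v_0,w_1)=(w,u,v,y)$.

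This is the repetitive category of the hereditary algebra $H=\operatorname{End}(w\oplus u\oplus v)$, which has type $A_3$. The $M_i$ are the six indecomposable $H$-modules. Happel's theorem [Ha, II.4.9] gives a triangle equivalence $D^b(\operatorname{mod}H)\simeq\underline{\mathcal A}$ extending the inclusion of $\operatorname{mod}H$. Both cited results hold over any field.

Hence $\underline{\mathcal A}\simeq\mathcal D$ as triangulated categories. Each indecomposable of $\underline{\mathcal A}$ is a shift of exactly one $M_i$, and we say that it has **type $i$**.

### The reference octahedron

In $\mathcal D$, let $X\xrightarrow fY\xrightarrow gZ$ be the desuspension of $u\xrightarrow ay\to z$. Fix an octahedron $\mathcal O$ on this pair. Its six objects are indecomposable, and each has endomorphism ring $k$.

We have $V\cong w$ and $W\cong v$. Since $\operatorname{Hom}(u,w)=0=\operatorname{Hom}(u,v)$, Lemma 2.1 shows that $\mathcal O$ is good. Exactness gives the images of the third maps of its six triangles:

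| Triangle | Third map | Image | Type |
|---|---|---|---|
| (MV1) | $\Sigma f\circ h''$ | $M_1$ | 1 |
| on $f$ | $f''$ | $\ker(u\twoheadrightarrow M_2)$ | 2 |
| on $h$ | $h''$ | $\ker(u\twoheadrightarrow M_3)$ | 3 |
| on $g$ | $g''$ | $M_4$ | 4 |
| on $j$ | $j''$ | $M_5$ | 5 |
| (MV2) | $\Sigma(h'g)$ | $y/M_6$ | 6 |

**Lemma 3.1** (see also [CO, Prop. 3.2]). Every distinguished triangle in $\mathcal D$ is a direct sum of distinguished triangles, each having at most four indecomposable summands in its three terms together.

*Proof.* A morphism between projective-injectives of $\mathcal A$ is a direct sum of morphisms $P\to0$, morphisms $0\to P$, and composites $P_M\twoheadrightarrow M\hookrightarrow Q_M$. Here $M$ is indecomposable, with projective cover $P_M$ and injective envelope $Q_M$.

Only the last kind, with $M$ not projective, gives a nontrivial triangle. By the table, such an $M$ is a summand of the image of a map in some rotation of one of the six triangles of $\mathcal O$. So $P_M\to Q_M$ is a summand of that map, and its triangle is a summand of that rotation. Each of the six triangles has three or four indecomposable summands. ∎

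**Lemma 3.2.** Every short exact sequence in $\mathcal A$ is a direct sum of short exact sequences, each involving at most four types.

*Proof.* Let $\xi\colon0\to M'\xrightarrow{d}M\to M''\to0$ be an indecomposable sequence. Let $\underline d$ be the corresponding object in the category of arrows of $\underline{\mathcal A}$.

The homomorphism $\operatorname{End}(\xi)\to\operatorname{End}(\underline d)$ is surjective. Indeed, suppose that $\mu d-d\mu'=st$, where $t\colon M'\to P$ and $P$ is projective-injective. Extend $t$ to $\hat t\colon M\to P$. Then $(\mu',\mu-s\hat t)$ commutes with $d$ and has the same stable class as $(\mu',\mu)$.

Now lift an idempotent $\bar e\in\operatorname{End}(\underline d)$ to some $r\in\operatorname{End}(\xi)$. Choose a polynomial $T^nq(T)$ annihilating $r$, with $n\ge1$ and $q(0)\ne0$. Choose $\pi\in k[T]$ congruent to $0$ modulo $T^n$ and to $1$ modulo $(T-1)q(T)$. Then $\pi(r)$ is an idempotent lifting $\pi(\bar e)=\bar e$. Since $\xi$ is indecomposable, $\bar e$ is $0$ or $1$.

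Thus the triangle of $\xi$ in $\underline{\mathcal A}\simeq\mathcal D$ is zero or indecomposable. Apply Lemma 3.1. ∎

## 4. A bimodule, and marked maps

Put
$$E=\{x\in k^6: x_1+\dots+x_6=0\}.$$
Any five coordinates of $x\in E$ can be prescribed freely.

Let $k^{123}$ and $k^{145}$ be the coordinate spaces with the indicated indices. Using coordinate projections, define an $A$-module and two submodules:

$$N_y=\big(k^{123}\leftarrow E\to k^{145}\big),$$
$$N_u=\big(k^{123}\leftarrow\{x\in E:x_2=x_5=x_6=0\}\to\{x_5=0\}\big),$$
$$N_v=\big(\{x_3=0\}\leftarrow\{x\in E:x_3=x_4=x_6=0\}\to k^{145}\big).$$

The inclusions $N_u\to N_y\leftarrow N_v$ make $N=N_u\oplus N_y\oplus N_v$ an $A$-bimodule of dimension $7+11+7=25$.

Let $G=-\otimes^{\mathbf L}_AN\colon\mathcal D\to\mathcal D$. It sends $u\to y\leftarrow v$ to $N_u\to N_y\leftarrow N_v$. It extends to an exact endofunctor of $\mathcal A$ that preserves projectives [N2, §5.3].

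We have $\operatorname{Hom}(y,Gy)=E$. Every $x\colon y\to N_y$ carries the submodule $u$ into $N_u$ and the submodule $v$ into $N_v$. It therefore defines a bimodule map $A\to N$, and hence a natural transformation
$$\theta^x\colon\mathrm{id}\to G$$
on $\mathcal D$ and on $\mathcal A$. This is linear in $x$, and $\theta^x_y=x$.

**Lemma 4.1.** If $M$ has type $i$, then $\theta^x_M\equiv0$ if and only if $x_i=0$.

*Proof.* By naturality and (F2), we may take $M=M_i$.

First let $M\subset y$. By (F1), $\theta^x_M\equiv0$ if and only if $\theta^x_M$ extends to a map $y\to GM$. Equivalently,
$$x\in (GM)(y)+K_M,\qquad\text{where } K_M=\{x\in E:x|_M=0\}.$$
By exactness of $G$, we have $(GI)(P)=N_u(P)$ and $(GJ)(P)=N_v(P)$ for $P=u,v,y$. We obtain the following subspaces of $E$:

| $M$ | $(GM)(y)$ | $K_M$ | Sum |
|---|---|---|---|
| $M_1$ | $0$ | $x_1=0$ | $x_1=0$ |
| $M_2$ | $x_2=x_5=x_6=0$ | $x_1=x_2=x_3=0$ | $x_2=0$ |
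| $M_4$ | $x_3=x_4=x_6=0$ | $x_1=x_4=x_5=0$ | $x_4=0$ |
| $M_6$ | $x_6=0$ | $0$ | $x_6=0$ |

Only $K_{M_1}$ needs comment. By (2), $M_1$ is the image of $w\to u\to y$. So $x|_{M_1}=0$ if and only if $(xa,0)=x'\circ(a,-b)$ for some $x'\in E$. This asks for $(x_1',x_2',x_3')=(x_1,x_2,x_3)$ and $x_1'=x_4'=x_5'=0$. It is solvable exactly when $x_1=0$.

Next, $M_3=\operatorname{Im}(u\to z)\subset z$. The space $(GM_3)(z)$ is a quotient of
$$\operatorname{Hom}(z,N_u)=\ker\big(N_u(y)\to N_u(v)\big)=0.$$
By (F1), $\theta^x_{M_3}\equiv0$ therefore means $\theta^x_{M_3}=0$. This holds exactly when $xa\in(GJ)(u)=N_v(u)$, that is, when $x_3=0$. The case of $M_5$ is symmetric. ∎

**Fix $c\in k^6$ with $c_1+\dots+c_6\ne0$**, for example $c=(0,0,0,0,0,1)$.

Decompose $M\in\mathcal A$ into indecomposables. On a summand of type $i$, take $\theta^x$ for some $x\in E$ with $x_i=c_i$. On a projective summand, take any $\theta^x$. Let $\zeta_M\colon M\to GM$ be the direct sum of these maps. Call $\varphi\colon M\to GM$ **marked** if $\varphi\equiv\zeta_M$.

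**Proposition 4.2.** This notion is independent of the choices, and it has the following properties.

- **(M1)** If $\varphi,\varphi'$ are marked on $M,M'$ and $t\colon M\to M'$ is any map, then $Gt\circ\varphi\equiv\varphi'\circ t$.
- **(M2)** Every short exact sequence $\xi$ has a morphism $\xi\to G\xi$ whose three components are marked.
- **(M3)** Suppose that $\xi$ has projective middle term. In any morphism $\xi\to G\xi$, the left component is marked if and only if the right one is.
- **(M4)** Let $L,L'\subset Q$, with $Q$ projective. There is $\beta\colon Q\to GQ$ that sends $L$ into $GL$ and $L'$ into $GL'$, and induces marked maps on $L$, $L'$, $L/(L\cap L')$ and $L'/(L\cap L')$.

*Proof.* A matrix entry of $Gt\circ\zeta_M-\zeta_{M'}\circ t$ involves at most two types. By Lemma 4.1, modulo projectives we may use the same $x$ for both. The entry then vanishes by naturality of $\theta^x$. This proves (M1). The case $t=1$ proves independence of the choices.

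For (M2), Lemma 3.2 reduces us to a sequence involving at most four types. Choose $x\in E$ with $x_i=c_i$ for those types, and use $\theta^x$.

For (M3), subtract the morphism given by (M2) and apply (F2).

For (M4), put $C=L\cap L'$. Apply (M2) to $C\subset L$ and $C\subset L'$, obtaining maps $\varphi$ on $L$ and $\varphi'$ on $L'$. The difference $\varphi|_C-\varphi'|_C\colon C\to GC$ factors through an injective. It therefore extends to some $\epsilon\colon L'\to GC$ with $\epsilon\equiv0$.

Add $\epsilon$ to $\varphi'$. The result is still marked and induces the same map on $L'/C$. It now agrees with $\varphi$ on $C$. Glue the two maps on $L+L'$, and extend to $Q$ using injectivity of $GQ$. ∎

By Lemma 4.1, if $M$ has type $i$, then
$$\theta^x_M\text{ is marked}\iff x_i=c_i.\tag{3}$$

## 5. The algebra

Let $B=A\oplus N$ be the trivial extension, so that $N^2=0$. Define
$$\Lambda=\begin{pmatrix}B&N\\B&B\end{pmatrix}\Big/\begin{pmatrix}0&0\\N&N\end{pmatrix}=\begin{pmatrix}B&N\\A&A\end{pmatrix}.$$
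Its dimension is $30+25+5+5=65$. This Auslander-type enlargement of $B$ serves only to make the global dimension finite.

Let $\varepsilon_1,\varepsilon_2$ be the diagonal idempotents, and put
$$K=\Lambda\varepsilon_2\Lambda=\begin{pmatrix}N&N\\A&A\end{pmatrix}.$$
Then $\Lambda/K=A$. The upper left copy of $N$ is an ideal of $\Lambda$, annihilated by $K$ on both sides.

**Lemma 5.1.** The global dimension of $\Lambda$ is at most $4$.

*Proof.* The algebra $\varepsilon_2\Lambda\varepsilon_2=A$ is hereditary, and $\varepsilon_2\Lambda$ is free as a left $A$-module. So every module $L\otimes_A\varepsilon_2\Lambda$ has projective dimension at most $1$. This applies to $K\cong\Lambda\varepsilon_2\otimes_A\varepsilon_2\Lambda$.

Hence $\Lambda/K$ has projective dimension at most $2$, and every $\Lambda/K$-module has projective dimension at most $3$. For any $\Lambda$-module $L$, the kernel and cokernel of the module map $L\varepsilon_2\otimes_A\varepsilon_2\Lambda\to L$ are $\Lambda/K$-modules. The claim follows. ∎

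Put $\mathcal T=K^b(\operatorname{proj}\Lambda)\simeq D^b(\operatorname{mod}\Lambda)$. We call its usual distinguished triangles *standard*. There are exact functors
$$p=-\otimes_\Lambda A\colon\mathcal T\to\mathcal D,\qquad \mathsf i=-\otimes_A\varepsilon_1\Lambda\colon\mathcal D\to\mathcal T,\qquad p\,\mathsf i=\mathrm{id}.$$

For $S,S'\in\mathcal T$ and $\alpha\colon pS\to GpS'$, let $\iota(\alpha)\colon S\to S'$ be the composite
$$S\to S\otimes_\Lambda A\xrightarrow{\alpha}S'\otimes_\Lambda N\to S'.$$
The last map comes from the ideal $N\subset\Lambda$. The map $\iota$ is linear, and by construction
$$t\circ\iota(\alpha)\circ s=\iota(Gpt\circ\alpha\circ ps),\qquad p\,\iota(\alpha)=0.\tag{4}$$
Thus $\iota(\alpha')\iota(\alpha)=0$, and every endomorphism $1+\iota(\alpha)$ is invertible.

Since $\varepsilon_1\Lambda\varepsilon_1=A\oplus N$, for $S,S'\in\mathcal D$ we have a bijection
$$\mathcal D(S,S')\oplus\mathcal D(S,GS')\xrightarrow{\ \sim\ }\mathcal T(\mathsf iS,\mathsf iS'),\qquad(t,\alpha)\mapsto \mathsf it+\iota(\alpha).\tag{5}$$

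## 6. The new triangulation

Let $\delta\colon S\to S'$ be a morphism in $\mathcal T$. Factor $p\delta$ as an epimorphism followed by a monomorphism:
$$pS\xrightarrow{e}M\xrightarrow{m}pS'.$$
For $\varphi\colon M\to GM$, put
$$\delta_\varphi=\delta+\iota(Gm\circ\varphi\circ e).$$
We can lift $\varphi$ to $\alpha\colon pS\to GpS$, and extend it to $\beta\colon pS'\to GpS'$. For any such lift and extension, (4) gives
$$\delta_\varphi=\delta\circ(1+\iota\alpha)=(1+\iota\beta)\circ\delta.\tag{6}$$

**Definition.** A **new triangle** is a triangle $(s,t,\delta_\varphi)$, where $(s,t,\delta)$ is standard and $\varphi$ is marked.

### Proof of Theorem A(1)

**(TR1).** Every morphism begins a new triangle. Standard triangles with third map zero are new. Closure under isomorphism follows from (4) and (M1).

**(TR3).** Let $(s,t,\delta_\varphi)$ and $(s',t',\delta'_{\varphi'})$ be new, and suppose that $r_2s=s'r_1$. Choose $r_3$ completing $(r_1,r_2)$ to a morphism of the underlying standard triangles. It induces a map $r\colon M\to M'$ between the images of $p\delta$ and $p\delta'$. By (4),
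$$\delta'_{\varphi'}r_3-\Sigma r_1\circ\delta_\varphi=\iota\big(Gm'\circ(\varphi'r-Gr\circ\varphi)\circ e\big).$$
By (M1) and (F1), we have $\varphi'r-Gr\circ\varphi=Ge'\circ\sigma\circ m$ for some $\sigma$. The right side therefore equals
$$\delta'\iota(\sigma)\delta=\delta'_{\varphi'}\iota(\sigma)\delta.$$
Since $\delta t=0$, the map $r_3-\iota(\sigma)\delta$ is the required third component.

**(TR2).** Let $(s,t,\delta_\varphi)$ be new. Write $\delta_\varphi=\tau\delta$ with $\tau=1+\iota\beta$, as in (6). Put $\ell=-\Sigma s\circ\tau^{-1}$. Then $(t,\tau\delta,\ell)$ is standard.

The kernel of $p\ell$ is $\operatorname{Im}p\delta$. By (M3), $\beta$ induces a marked map $\psi$ on $\operatorname{Im}p\ell$. By (6), $\ell_\psi=\ell\tau=-\Sigma s$. Hence $(t,\delta_\varphi,-\Sigma s)$ is new.

By (6), new triangles give long exact Hom sequences. Together with (TR3), this shows that two new triangles on the same first map are isomorphic, by an isomorphism that is the identity on the first two objects.

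Conversely, suppose that the rotation of a triangle $(s,t,d)$ is new. Then $(-\Sigma s,-\Sigma t,-\Sigma d)$ is new. It is isomorphic to the triple rotation of any new triangle on $s$. Desuspending this isomorphism shows that $(s,t,d)$ is new.

**(TR4).** By the uniqueness just noted, it suffices to construct one new octahedron on each composable pair $(f,g)$ of $\mathcal T$. Start with a standard octahedron, in the notation of §1. Apply (M4) to
$$L=\operatorname{Im}p\Sigma f,\qquad L'=\operatorname{Im}pg''=\ker p\Sigma g$$
inside $p\Sigma Y$, obtaining $\beta$. Lift $\beta|_L$ to $\alpha\colon p\Sigma X\to Gp\Sigma X$. Put $\sigma=1+\iota\alpha$ and $\tau=1+\iota\beta$. Then $\tau\circ\Sigma f=\Sigma f\circ\sigma$.

Replace $f'',h'',g'',j''$ by
$$\sigma f'',\qquad\sigma h'',\qquad\tau g'',\qquad\Sigma f'\circ\tau g''.$$
The identities (1) still hold. By (4), each replacement has the form $\delta\mapsto\delta_\varphi$, where $\varphi$ is induced by $\alpha$ or $\beta$ on $\operatorname{Im}p\delta$. The four images are, respectively,
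$$\ker(p\Sigma X\twoheadrightarrow L),\qquad\ker\big(p\Sigma X\twoheadrightarrow L/(L\cap L')\big),\qquad L',\qquad L'/(L\cap L').$$
The induced maps are marked by (M4) and (M3). So all four triangles are new. ∎

## 7. There is no good octahedron

We now omit $\mathsf i$ from the notation and regard $\mathcal D$ as a non-full subcategory of $\mathcal T$.

**Lemma 7.1.** Let $(s,t,\delta)$ be distinguished in $\mathcal D$, put $M=\operatorname{Im}\delta$, and let $\varphi\colon M\to GM$ be any map. If $(s,t,\delta_\varphi)$ is new, then $\varphi$ is marked.

*Proof.* Choose a marked map $\psi$ on $M$. By (TR3) for new triangles, there is $r$ with $rt=t$ and $\delta_\psi r=\delta_\varphi$. Then $r=1+q\delta$ for some $q$. Write $q=q_0+\iota q_1$ using (5). We get
$$\iota\big(Gm\,(\varphi-\psi)\,e\big)=\delta_\psi q\delta=\delta q_0\delta+\iota\big(G\delta\,q_1\,\delta+Gm\,\psi\,e\,q_0\,\delta\big).$$
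By (5), $\delta q_0\delta=0$, and so $eq_0m=0$. Now compare the second components and cancel $Gm$ and $e$. This gives $\varphi-\psi=Ge\circ q_1\circ m\equiv0$. ∎

### Proof of Theorem A(2)

Let $(f,g)$ be the base of the reference octahedron $\mathcal O$. Suppose that this pair has a good octahedron in $\mathcal T^\sharp$. We write its maps with tildes, and those of $\mathcal O$ without.

**Step 1: normalization.** By uniqueness of new triangles, we may assume that the objects are those of $\mathcal O$ and that
$$\tilde f'=f',\qquad\tilde g'=g',\qquad\tilde h'=h',\qquad p\tilde h''=h''.$$

Since $(\tilde j-j)f'=0$, we have $\tilde j-j=sf''$ for some $s\colon\Sigma X\to V$. As $\mathcal D(\Sigma X,V)=0$, the map $s$ lies in the image of $\iota$. So $\omega=1+sh''$ is an automorphism of $V$ with
$$p\omega=1,\qquad\omega h'=h',\qquad\omega j=\tilde j.$$
Transporting the octahedron along $\omega^{-1}$, we may also assume that $\tilde j=j$.

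Now $\tilde j'j=0$, so $\tilde j'=\chi j'$ for some endomorphism $\chi$ of $W$. Then $\chi g'=\tilde j'h'=g'$. Since $g'\ne0$ and $\operatorname{End}_{\mathcal D}(W)=k$, we get $p\chi=1$. So $\chi$ is invertible by (5). Transporting along $\chi^{-1}$, we may also assume that $\tilde j'=j'$.

**Step 2: a single $x\in E$ determines the remaining maps.** Since $\tilde h''h'=0$, we have $\tilde h''=\sigma h''$ for some endomorphism $\sigma$ of $\Sigma X=u$. As $p\tilde h''=h''\neq0$, we have $p\sigma=1$.

By (1), the map $(\Sigma f\circ\sigma,\,-\tilde g'')$ annihilates $\binom{h''}{j'}$. The triangle (MV2) of $\mathcal O$ is standard. Hence there is an endomorphism $\tau$ of $\Sigma Y=y$ with
$$\tau\circ\Sigma f=\Sigma f\circ\sigma,\qquad\tilde g''=\tau g''.$$

The first equation gives $p\tau=1$. By (5) and the equality $\operatorname{Hom}(y,Gy)=E$, we have $\tau=1+\iota\theta^x_y$ for some $x\in E$. The same equation then gives $\sigma=1+\iota\theta^x_u$, because $\operatorname{Hom}(u,N_u)\to\operatorname{Hom}(u,N_y)$ is injective.

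Put $\rho_S=1+\iota\theta^x_S$ for $S\in\mathcal D$. These automorphisms commute with all morphisms of $\mathcal D$. By (1),
$$\tilde f''=\rho f'',\qquad\tilde g''=\rho g'',\qquad\tilde h''=\rho h'',\qquad\tilde j''=\rho j''.$$

**Step 3: the contradiction.** We claim that $(s,t,\rho\delta)$ is new for each of the six triangles $(s,t,\delta)$ of $\mathcal O$.

For the four faces and for (MV1), these are exactly the corresponding triangles of the supposed good octahedron. For (MV2), the triple $(1,\rho\oplus1,\rho)$ is an isomorphism
$$\Big(\tbinom{h''}{j'},\ (\Sigma f,-g''),\ \rho\,\Sigma(h'g)\Big)\ \cong\ \Big(\tbinom{\rho h''}{j'},\ (\Sigma f,-\rho g''),\ \Sigma(h'g)\Big),$$
and the right side is new by assumption. This proves the claim.

By (6), $\rho\delta=\delta_\varphi$ with $\varphi=\theta^x_{\operatorname{Im}\delta}$. Lemma 7.1 shows that $\theta^x$ is marked on all six images. These images have all six types, so (3) gives $x_i=c_i$ for $i=1,\dots,6$. But $\sum x_i=0$ and $\sum c_i\ne0$. ∎

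## 8. Proof of Corollary B

### (1) Higher triangulations

Heller triangulated categories with split idempotents have good octahedra [Kü, §3.4]. This proves the second assertion.

A triangulation of order $3$ provides a class of octahedra with three properties:

- Every composable pair is the base of a member.
- Every morphism between bases of members extends to a morphism of octahedra.
- The class is closed under isomorphism and translation.

The translate of an octahedron has base $(j,h'')$, and its triangle (MV1) is the original (MV2). So it suffices to show that (MV1) is distinguished for every member. Then every member is good, which contradicts Theorem A.

Put $S=U\oplus Z$ and $s=\binom{f'}{g}$. Choose a distinguished triangle $C\xrightarrow rY\xrightarrow sS\xrightarrow t\Sigma C$. Take a member with base $(r,s)$, and give its data the index $1$. Since $sr=0$, we may assume that
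$$U_1=S,\quad f_1'=s,\quad f_1''=t,\quad V_1=S\oplus\Sigma C,\quad h_1'=\tbinom10,\quad h_1''=(0,1).$$
By (1), $j_1=\binom{1+\mu t}{t}$ for some $\mu$. With $\kappa=\binom\mu1$, we have $j_1-h_1'=\kappa t$ and $h_1''\kappa=1$.

Since $f'r=0$, we can write $r=fn$. Extend the morphism of bases $(n,1_Y,\mathrm{pr}_Z)$ to the octahedra, with components $\lambda\colon U_1\to U$ and $\chi\colon V_1\to V$. From $\lambda s=f'$ we get $\lambda=\mathrm{pr}_U+\nu t$ for some $\nu$. Then $\gamma=\chi\kappa-j\nu$ satisfies
$$\gamma t=(j,-h'),\qquad\Sigma f\circ h''\circ\gamma=\Sigma r.$$

So $(1,1,-\gamma)$ is a morphism from the distinguished triangle $(s,t,-\Sigma r)$ to (MV1). The latter gives long exact Hom sequences, by the Barratt–Whitehead lemma applied to $(1_X,g,j)$. The five lemma shows that $\gamma$ is invertible. Hence (MV1) is distinguished.

### (2) Filtered enhancements

Let $\mathcal F$ be a filtered triangulated category over a triangulated category $\mathcal C$. By [Be, Appendix, A.1 and A.3], there are triangulated subcategories $\mathcal F(\le n)$ and $\mathcal F(\ge n)$, increasing and decreasing in $n$ respectively. There is also an exact functor $\omega\colon\mathcal F\to\mathcal C$. They satisfy:

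- $\operatorname{Hom}(\mathcal F(\ge n+1),\mathcal F(\le n))=0$.
- $\omega$ restricts to an equivalence on $\mathcal F_n=\mathcal F(\le n)\cap\mathcal F(\ge n)$.
- $\omega$ is bijective on morphisms from $\mathcal F(\le n)$ to $\mathcal F(\ge n)$.

Given $(f,g)$ in $\mathcal C$, lift $X,U,W$ to $\hat X\in\mathcal F_2$, $\hat U\in\mathcal F_1$ and $\hat W\in\mathcal F_0$. Lift $f''$ and complete it to a triangle $\hat X\to\hat Y\to\hat U\to\Sigma\hat X$. Then $\hat Y\in\mathcal F(\ge1)$. So we can lift $g''$ and complete it to a triangle $\hat Y\to\hat Z\to\hat W\to\Sigma\hat Y$.

The pair $\hat X\to\hat Y\to\hat Z$ lifts $(f,g)$ up to isomorphism. In an octahedron on it, $\hat V$ and $\hat W$ lie in $\mathcal F(\le1)$, while $\Sigma\hat X\in\mathcal F(\ge2)$. This octahedron is good by Lemma 2.1, and so is its image under $\omega$. By Theorem A, $\mathcal C$ cannot be $\mathcal T^\sharp$.

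### (3) Tilting

New and standard triangles have the same objects and the same first two maps. Hence $\operatorname{proj}\Lambda$ generates $\mathcal T^\sharp$ under shifts and cones. Also $\operatorname{Hom}(\Lambda,\Sigma^n\Lambda)=0$ for $n\ne0$, so $\Lambda$ is a tilting object. By Example 2.2 and Theorem A, the categories $\mathcal T$ and $\mathcal T^\sharp$ are not triangle equivalent.

### (4) Realization functors

For the same reason, the standard t-structure of $\mathcal T$ is a bounded t-structure on $\mathcal T^\sharp$, with heart $\operatorname{mod}\Lambda$. A realization functor is an exact functor $D^b(\operatorname{mod}\Lambda)=\mathcal T\to\mathcal T^\sharp$ extending the inclusion of the heart.

Such a functor is bijective on $\operatorname{Hom}(P,\Sigma^nP')$ for all projective $P,P'$ and all $n$. Projectives generate both sides, so it is an equivalence by dévissage. This contradicts part (3).

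### (5) Weight complexes

Likewise, brutal truncation defines a bounded weight structure on $\mathcal T^\sharp$, with heart $\operatorname{proj}\Lambda$. The weak weight complex functor takes values in a quotient of $K(\operatorname{proj}\Lambda)$ by a square-zero ideal, and on the heart it is the inclusion in degree zero [Bo, §3]. This ideal vanishes between complexes concentrated in degree zero.

A strong weight complex functor is an exact lift $\mathcal T^\sharp\to K(\operatorname{proj}\Lambda)$ of the weak one. Its restriction to the heart is therefore isomorphic to the inclusion. By the same dévissage, it induces a triangle equivalence $\mathcal T^\sharp\simeq K^b(\operatorname{proj}\Lambda)=\mathcal T$. This again contradicts part (3). ∎
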